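\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sd}{Sd}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\f}{\varphi}
\newcommand{\id}{\mathrm{id}}
\newcommand{\MM}{\widetilde M}

\title{HOMOTOPY OF AUTOMORPHISMS OF\\ FREE ARAKI--WOODS FACTORS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a free Araki--Woods factor and $\Aut(M)$ its automorphism group, with the $u$-topology. We compute all the homotopy groups of $\Aut(M)$ and $\Out(M)$ in the tracial, almost periodic and Lebesgue cases. For the free group factor, $\Aut(M)$ is contractible and locally contractible. For an almost periodic factor it is connected, its fundamental group is Connes' invariant $\Sd(M)$, and its higher homotopy groups vanish. For the type III$_1$ factor with countable Lebesgue spectrum it is contractible.

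It follows that in the first and last cases the Polish group $\Out(M)$ is an Eilenberg--MacLane space $K(\Z,3)$.
\end{abstract}

\section{Introduction}

The homotopy type of the automorphism group of an operator algebra governs the bundles which have that algebra as fibre. The first computation is due to Dixmier and Douady \cite{DD}, for the type I$_\infty$ factor, where one gets a $K(\Z,2)$. Popa and Takesaki \cite{PT} proved that the automorphism groups of the hyperfinite factors of type II are contractible, and that in type III$_\lambda$, $0<\lambda<1$, the fundamental group is $\Z$. Three decades later Ozawa \cite{Oz} proved contractibility for the hyperfinite III$_1$ factor, and more generally for the approximately inner automorphisms of any strongly stable von Neumann algebra. Part of the interest of type III$_1$ comes from topology, where these factors provide models for Eilenberg--MacLane spaces (\cite{ST}, \cite{He}). The outer automorphism group of the hyperfinite III$_1$ factor is not Hausdorff, however, so it can play the role of a $K(\Z,3)$ only as a homotopy quotient.

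These results rest on approximation by inner automorphisms. In a full factor the inner automorphisms form a closed subgroup. Then $\Out(M)$ is a Polish group, but such approximation says nothing about it. Rigidity methods determine this group for certain specially constructed factors (see for instance \cite{NV}). No such description is available for the free group factors, or for their type III analogues, the free Araki--Woods factors of Shlyakhtenko \cite{Sh1}.

Here we determine the homotopy groups of $\Aut(M)$ for the following factors.
\begin{enumerate}
\item[(I)] The free group factor. Then $\Aut(M)$ is contractible, and has a basis of contractible open sets.
\item[(II)] Any almost periodic free Araki--Woods factor of type III. Then $\Aut(M)$ is arcwise connected, and
$$\pi_1(\Aut(M))\cong\Sd(M),\qquad \pi_n(\Aut(M))=0\quad(n\ge2).$$
\item[(III)] The free Araki--Woods factor with countable Lebesgue spectrum, which is of type III$_1$. Then $\Aut(M)$ is contractible.
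\end{enumerate}
In cases (I) and (III) we deduce that the topological group $\Out(M)$ is itself a $K(\Z,3)$. By this we mean that it is arcwise connected and that its only nonzero homotopy group is $\pi_3=\Z$.

In section 3 we contract the group of automorphisms which preserve the free quasi-free state $\f$. The scheme is the one used by Dadarlat and Pennig \cite{DP} for strongly self-absorbing C$^*$-algebras, with free products in place of tensor products. The bare contractibility of $\Aut(L(\F_\infty))$ needs nothing else, and may be known to specialists (compare \cite{Oz}). We arrange the contraction so that it also preserves small neighbourhoods of the identity.

The main difficulty is in type III, where an automorphism $\alpha$ moves $\f$ and the free product $\alpha*\id$ is not defined. In section 4 we treat case (II) by means of fibrations obtained from Michael's selection theory, which was brought into this subject in \cite{PT}. Their fibres are built from unitary groups of centralizers, as in the computation of homotopy groups of state orbits in \cite{AV}.

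Case (III) takes two further steps. In section 5 we show that the unitaries in the Connes--St\o rmer transitivity theorem can be chosen continuously on the whole space of faithful normal states. In section 6 we show that the free product with a factor of Lebesgue spectrum allows a continuous change of state on the other factor. The contraction is assembled in section 7.

\section{Preliminaries and notations}

Von Neumann algebras have separable predual and act in standard form; see \cite{Ta} for modular theory. We write $\xi_\psi$ for the vector of the positive cone which implements a normal state $\psi$. We put $\eta a=Ja^*J\eta$ for vectors $\eta$, and $u\psi u^*=\psi(u^*\,\cdot\,u)$. Unitary groups carry the strong operator topology.

If $\f$ is a faithful normal state, the canonical implementation of an automorphism $\alpha$ is
$$U_\alpha(x\xi_\f)=\alpha(x)\xi_{\f\circ\alpha^{-1}}.$$
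The $u$-topology is the topology of strong convergence of the $U_\alpha$ \cite{Ha}, and it is Polish. In particular $\alpha_n\to\alpha$ as soon as
\begin{equation}\label{conv}
\|\f\circ\alpha_n^{-1}-\f\circ\alpha^{-1}\|\to0\quad\text{and}\quad\alpha_n(x)\to\alpha(x)\text{ strongly}
\end{equation}
for all $x$ in a generating set of selfadjoint elements.

We recall the construction of \cite{Sh1}; see also \cite{Va}. Let $H$ be a standard subspace of a complex Hilbert space $H_\C$, that is, a closed real subspace with $H\cap iH=0$ and $H+iH$ dense. Let $J\Delta^{1/2}$ be the polar decomposition of $h+ik\mapsto h-ik$. On the full Fock space of $H_\C$ let $\ell(h)$ be the left creation operator, and put
$$s(h)=\ell(h)+\ell(h)^*,\qquad \Gamma(H)=\{s(h):h\in H\}''.$$
The vacuum is cyclic and separating, and defines the free quasi-free state $\f$. The modular unitaries act by $\Delta^{it}$ on each letter of a word. The modular conjugation reverses the word and applies $J$ to each letter. The algebra $\Gamma(H_1\oplus H_2)$ is the free product of $\Gamma(H_1)$ and $\Gamma(H_2)$, and $\Gamma(H)$ is a full factor when $\dim H\ge2$.

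Let $L$ be the real Hilbert space $L^2(0,1)$. From now on
$$H=K\otimes L,\qquad M=\Gamma(H),$$
where $K\ne0$ is a separable standard subspace. The three cases of the introduction are as follows.
\begin{enumerate}
\item[(I)] $K=\R$. Then $M\cong L(\F_\infty)$ and $\f$ is the trace.
\item[(II)] $\Delta_K\neq1$ is diagonalizable. Let $\Lambda\subset\R_+^*$ be the group generated by its eigenvalues. Almost periodic free Araki--Woods factors of type III are classified by $\Lambda$ \cite{Sh1}, so each of them is of this form.
\item[(III)] $K_\C=L^2(\R)$, $(\Delta_K^{it}k)(y)=k(y-t)$, and $J_K$ is complex conjugation. Then $M$ is of type III$_1$.
\end{enumerate}

For $0<t<1$ let $v_t$ and $w_t$ be the isometries of $L$ onto $L^2(t,1)$ and $L^2(0,t)$ given by increasing affine changes of variable. The row
$$D_t=(v_t\ \ w_t):L\oplus L\to L$$
is orthogonal and strongly continuous in $t$. As $t\to0$ we have $v_tf\to f$, and therefore $D_t^*f\to f\oplus0$.

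A properly infinite algebra $N$ contains a unital copy of $B(L_\C)$. Fixing one, we regard $v_t,w_t$ as elements of $N$. For a contraction $a\in N$ put
\begin{equation}\label{halmos}
Z_t(a)=D_t\begin{pmatrix}a&-(1-aa^*)^{1/2}\\(1-a^*a)^{1/2}&a^*\end{pmatrix}D_t^*.
\end{equation}
This is a unitary of $N$, jointly continuous in $t$ and $a$ for the strong$^*$ topology.

We call a space locally contractible if every neighbourhood of a point contains a smaller one which contracts inside it.

\begin{lemma}\label{unitary}
If $N$ is properly infinite, or if $N\cong L(\F_\infty)$, then $U(N)$ is contractible and locally contractible.
\end{lemma}
\begin{proof}
For $L(\F_\infty)$, Popa and Takesaki \cite{PT} construct a contraction which fixes $1$ and does not increase $\|\cdot\|_2$-distances. This gives both statements.

Let $N$ be properly infinite. On unitaries, $Z_t(u)$ extends continuously to $t=0$ by $Z_0(u)=u$. Fix $t_0\in(0,1)$. The path $Z_t(u)$, $0\le t\le t_0$, followed by $Z_{t_0}((1-r)u+r1)$, $0\le r\le1$, contracts $U(N)$ to $1$.

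Let $\xi$ be a separating unit vector and $\varepsilon>0$. Choose $t_0$ so that $\|D_t^*\xi-\xi\oplus0\|<\varepsilon$ for $t\le t_0$. If $\|u\xi-\xi\|<\varepsilon$ and $a=(1-r)u+r1$, then $\mathrm{Re}\langle a\xi,\xi\rangle>1-\varepsilon^2/2$. So the matrix in (\ref{halmos}) moves $\xi\oplus0$ by less than $\varepsilon$, and every unitary of the path moves $\xi$ by less than $3\varepsilon$.
\end{proof}

We shall use the following form of Michael's theorem \cite[Theorem 1.2]{Mi}. Consider a lower semicontinuous map from a paracompact space of dimension at most $n+1$ to an equi-$LC^n$ family of nonempty closed subsets of a complete metric space. Then it has a continuous selection on a neighbourhood of each point.

\begin{lemma}\label{michael}
Let $q:G\to Q$ be a continuous surjective homomorphism of Polish groups, with kernel $N$.
\begin{enumerate}
\item[a)] If $N$ is locally contractible, then $q$ is a Serre fibration.
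\item[b)] If $N$ is locally arcwise connected and $Q\cong\R$, then $G$ is homeomorphic to $N\times\R$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $q$ is open, by the open mapping theorem. Hence $x\mapsto q^{-1}(f(x))$ is lower semicontinuous for every continuous $f:X\to Q$. If $N$ is $LC^n$, left translation shows that its cosets form an equi-$LC^n$ family. So for $X$ paracompact with $\dim X\le n+1$, the pull-back of $q$ by $f$ has local sections, and is a locally trivial principal bundle. Taking cubes for $X$ gives a). Taking $n=0$ and $X=Q$ gives b).
\end{proof}

\begin{lemma}\label{out}
In any of the cases (I), (II), (III), suppose that $\Aut(M)$ is arcwise connected and that $\pi_n(\Aut(M))=0$ for $n\ge2$. Then $\Out(M)$ is arcwise connected,
$$\pi_1(\Out(M))\cong\pi_1(\Aut(M)),\qquad\pi_3(\Out(M))\cong\Z,$$
and its other homotopy groups vanish.
\end{lemma}
\begin{proof}
Since $M$ is full, $\Inn(M)$ is closed and is isomorphic to $U(M)/\mathbb T$ as a topological group. The condition $\f(u)>0$ defines a local section of $U(M)\to U(M)/\mathbb T$. By \ref{unitary}, $\Inn(M)$ is therefore a locally contractible $K(\Z,2)$. By \ref{michael}, $\Aut(M)\to\Out(M)$ is a Serre fibration, and its exact sequence gives the result.
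\end{proof}

\section{The group $\Aut(M,\f)$}

In this section $K$ is arbitrary. Put
$$\MM=\Gamma(H\oplus H)=(M,\f)*(M,\f).$$
Let $I_1,I_2:L^2(M)\to L^2(\MM)$ be the isometries given by the two summands.

Fix a finite dimensional subspace $L_0\subset L$, with projection $p_0$, and an isometry $T$ of $L$ onto $L_0^\perp$. The formula
$$Y_t(f\oplus g)=p_0f+TD_t(T^*f\oplus g)$$
defines orthogonal maps $L\oplus L\to L$. We have $Y_t^*f\to f\oplus0$ as $t\to0$, and $Y_t^*f=f\oplus0$ for $f\in L_0$. Let $R_t$ be the rotation of $L\oplus L$ by the angle $\pi t/2$, and put $O_t=Y_{t(1-t)}R_t^*$. Then $O_t^*f$ tends to $f\oplus0$ as $t\to0$ and to $0\oplus f$ as $t\to1$. Moreover
\begin{equation}\label{rot}
O_t^*f=\cos(\pi t/2)f\oplus\sin(\pi t/2)f,\qquad f\in L_0.
\end{equation}

Let $\Theta_t:L^2(\MM)\to L^2(M)$ be the second quantization of $1\otimes O_t$. These unitaries are strongly continuous in $t\in(0,1)$. They implement state preserving isomorphisms $\theta_t:\MM\to M$. Their adjoints tend strongly to $I_1$ as $t\to0$ and to $I_2$ as $t\to1$.

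\begin{lemma}\label{ends}
Let $t_n\in(0,1)$, $\beta_n\in\Aut(\MM)$ and $\alpha\in\Aut(M)$. Suppose that either $t_n\to0$ and $j=1$, or $t_n\to1$ and $j=2$. If $U_{\beta_n}I_j\to I_jU_\alpha$ strongly, then $\theta_{t_n}\beta_n\theta_{t_n}^{-1}\to\alpha$.
\end{lemma}
\begin{proof}
The canonical implementation of $\theta_{t_n}\beta_n\theta_{t_n}^{-1}$ is $\Theta_{t_n}U_{\beta_n}\Theta_{t_n}^*$. For $\eta\in L^2(M)$,
$$\|\Theta_{t_n}U_{\beta_n}\Theta_{t_n}^*\eta-U_\alpha\eta\|=\|U_{\beta_n}\Theta_{t_n}^*\eta-\Theta_{t_n}^*U_\alpha\eta\|.$$
Both vectors on the right tend to $I_jU_\alpha\eta$.
\end{proof}

\begin{theorem}\label{statepres}
The group $\Aut(M,\f)$ of automorphisms preserving $\f$ is contractible, and has a basis of contractible open sets.
\end{theorem}
\begin{proof}
Put $F(\alpha,0)=\alpha$, $F(\alpha,1)=\id$ and
$$F(\alpha,t)=\theta_t(\alpha*\id)\theta_t^{-1},\qquad0<t<1.$$
By (\ref{conv}) the map $\alpha\mapsto\alpha*\id$ is continuous, so $F$ is continuous for $0<t<1$. We have $U_{\alpha*\id}I_1=I_1U_\alpha$ and $U_{\alpha*\id}I_2=I_2$. Thus \ref{ends} gives joint continuity at both ends.

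Again by (\ref{conv}), the identity has a basis of neighbourhoods of the form
$$\mathcal V=\{\alpha:\|(\alpha(s(h))-s(h))\xi_\f\|<\varepsilon\text{ for }h\in S\},$$
with $S$ a finite subset of the algebraic tensor product of $K$ and $L$. Choose $L_0$ so that $S\subset K\otimes L_0$. For $h\in S$, (\ref{rot}) gives
$$\|(F(\alpha,t)(s(h))-s(h))\xi_\f\|=\cos(\pi t/2)\,\|(\alpha(s(h))-s(h))\xi_\f\|.$$
So $F$ contracts $\mathcal V$ inside itself.
\end{proof}

\begin{corollary}\label{free}
For $2\le n\le\infty$, the group $\Aut(L(\F_n))$ is contractible and has a basis of contractible open sets, and $\Out(L(\F_n))$ is a $K(\Z,3)$.
\end{corollary}
\begin{proof}
Automorphisms preserve the trace, so for $n=\infty$ this follows from \ref{statepres} and \ref{out}. For finite $n$ use the recent theorem that $L(\F_n)\cong L(\F_\infty)$ (\cite{OA}, \cite{Sh3}).
\end{proof}

That isomorphism theorem is not used anywhere else in the paper.

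\section{Almost periodic states}

In this section we are in case (II). Put $P=M\bar\otimes B(\ell^2)$, which is isomorphic to $M$, and $\omega=\f\otimes\mathrm{Tr}$. We need three known facts.
\begin{enumerate}
\item[(A)] The centralizer $M^\f$ is isomorphic to $L(\F_\infty)$, and $\Lambda$ is both the point spectrum of $\Delta_\f$ and the invariant $\Sd(M)$ (\cite{Sh1}, \cite{Va}). Thus $P^\omega=M^\f\bar\otimes B(\ell^2)$ is a II$_\infty$ factor with trace $\omega$.
\item[(B)] On a full factor with invariant $\Sd=\Lambda$, two $\Lambda$-almost periodic weights of infinite mass are unitarily conjugate up to a positive scalar \cite[Theorem 4.7]{Co}.
\item[(C)] If $p\in M^\f$ is a nonzero projection, then $(pMp,\f(p)^{-1}\f)\cong(M,\f)$ \cite{HN}.
\end{enumerate}

Consider the groups
$$G_1=\{(\beta,c)\in\Aut(P)\times\R_+^*:\omega\circ\beta=c\,\omega\},\qquad G_0=\{\beta\in\Aut(P):\omega\circ\beta=\omega\}.$$
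They are closed, hence Polish. Indeed, if $(\beta,c)$ is a limit of elements of $G_1$, lower semicontinuity of $\omega$ gives $\omega\circ\beta\le c\,\omega$. The same argument for the inverses gives equality.

\begin{lemma}\label{G0}
The group $G_0$ is arcwise connected and locally arcwise connected, and all its homotopy groups vanish.
\end{lemma}
\begin{proof}
Consider the continuous homomorphism
$$U(P^\omega)\rtimes\Aut(M,\f)\to G_0,\qquad(u,\alpha)\mapsto\Ad u\circ(\alpha\otimes\id).$$
Let $\beta\in G_0$. The elements $\beta(1\otimes e_{ij})$ are matrix units in the factor $P^\omega$, whose diagonal entries have trace $1$ and add up to $1$. So there is $u\in U(P^\omega)$ such that $\Ad u^*\circ\beta$ fixes $1\otimes B(\ell^2)$ pointwise. This automorphism has the form $\alpha\otimes\id$ with $\f\circ\alpha=\f$. Hence the homomorphism is onto.

Its kernel is $\{(u\otimes1,\Ad u^*):u\in U(M^\f)\}$. By (A), \ref{unitary} and \ref{statepres}, the kernel and the domain are contractible and locally contractible. The exact sequence given by \ref{michael} shows that $G_0$ is arcwise connected with trivial homotopy groups. It is locally arcwise connected because the homomorphism is open.
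\end{proof}

\begin{lemma}\label{G1}
The group $G_1$ is homeomorphic to $G_0\times\R$.
\end{lemma}
\begin{proof}
Let $0<t\le1$ and choose a projection $p\in M^\f$ with $\f(p)=t$. The projection $p\otimes1$ is equivalent to $1$ in $P^\omega$. Together with (C) this gives
$$(P,\omega)\cong(pMp\,\bar\otimes B(\ell^2),\f|_{pMp}\otimes\mathrm{Tr})\cong(P,t\omega).$$
So the homomorphism $(\beta,c)\mapsto c$ maps $G_1$ onto $\R_+^*$. Now apply \ref{G0} and \ref{michael} b).
\end{proof}

\begin{theorem}\label{ap}
Let $M$ be an almost periodic free Araki--Woods factor of type III. Then $\Aut(M)$ is arcwise connected, $\pi_1(\Aut(M))\cong\Sd(M)$, and $\pi_n(\Aut(M))=0$ for $n\ge2$.
\end{theorem}
\begin{proof}
Consider the continuous homomorphism
$$q:U(P)\rtimes G_1\to\Aut(P),\qquad(u,(\beta,c))\mapsto\Ad u\circ\beta.$$
It is onto, by (B) applied to the weights $\omega$ and $\omega\circ\alpha$, $\alpha\in\Aut(P)$. Its kernel consists of the elements $(u^*,(\Ad u,c))$, and is isomorphic to the Polish group
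$$W=\{(u,c)\in U(P)\times\R_+^*:\omega\circ\Ad u=c\,\omega\}.$$
The defining condition says that $u$ is an eigenoperator of $\sigma^\omega$, and forces $c\in\Lambda$.

Every element of $\Lambda$ occurs. Indeed, polar decomposition of an eigenoperator gives a nonzero partial isometry $v$ with the prescribed eigenvalue, and $v^*v,vv^*\in P^\omega$. Since $P^\omega$ is an infinite factor, it contains partial isometries $a_n,b_n$, $n\ge1$, with
$$a_n^*a_n=vv^*,\qquad b_nb_n^*=v^*v,\qquad\sum a_na_n^*=\sum b_n^*b_n=1.$$
Then $\sum a_nvb_n$ is a unitary with the same eigenvalue as $v$.

Thus $W/U(P^\omega)\cong\Lambda$. The subgroup $U(P^\omega)$ is closed and has countable index, so it is open by Baire's theorem. By \ref{unitary}, $W$ is locally contractible, its components are contractible, and $\pi_0(W)\cong\Lambda$. By \ref{michael}, $q$ is a Serre fibration. Its total space is arcwise connected with trivial homotopy groups, by \ref{unitary}, \ref{G0} and \ref{G1}. Hence $\Aut(P)$ is arcwise connected, and the exact sequence gives group isomorphisms $\pi_n(\Aut(P))\cong\pi_{n-1}(W)$ for $n\ge1$.
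\end{proof}

\begin{corollary}
For these factors $\Out(M)$ is arcwise connected. Its only nonzero homotopy groups are $\pi_1\cong\Sd(M)$ and $\pi_3\cong\Z$.
\end{corollary}
\begin{proof}
Apply \ref{out}.
\end{proof}

\section{Continuous transitivity of states}

For the rest of the paper we are in case (III). Let $\Sigma$ be the set of faithful normal states of $M$, with the norm topology. Connes and St\o rmer \cite{CS} proved that on a III$_1$ factor the unitary orbit of any normal state is norm dense in the set of normal states. We need the unitaries to depend continuously on the state.

We shall glue local choices by using free semicircular elements as coefficients. Whatever the number of terms, the resulting sum has a fixed distribution of singular values, and so it can be turned into a unitary with a controlled error. Free independence plays a similar regularizing role in Jekel's proof \cite{Je} that the unitary group of a II$_1$ factor is contractible.

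For $0<r<1$ let $M_r=\Gamma(K\otimes L^2(r,1))\subset M$, with $\f$-preserving conditional expectation $E_r$. As $r\downarrow0$ these algebras increase and generate $M$. Hence $\|\psi\circ E_r-\psi\|\to0$ for every normal state $\psi$.

\begin{lemma}\label{semi}
There are norm continuous paths $s_i(r)$ of selfadjoint elements of $M$, for $i\ge1$ and $0<r<1$, with the following properties.
\begin{enumerate}
\item[a)] As $r\to0$, $\|s_i(r)\xi_\f-\xi_\f s_i(r)\|\to0$ and $s_i(r)s_j(r)\to\delta_{ij}1$ weakly. Also $\|s_i(r)\|\le2$.
\item[b)] Let $w=\sum_if_i^{1/2}s_i(r)u_i$ be a finite sum, with $u_i\in U(M_r)$, $f_i\ge0$ and $\sum f_i=1$. Then for every $\delta>0$,
$$E_r\big(\delta(\delta+w^*w)^{-1}\big)\le\delta^{1/2}.$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g_r\in L^2(\R)$ be the real function whose Fourier transform is the indicator of $[-r,r]$. Let $k_r$ be the normalization of $\Delta_K^{-1/4}g_r$. Then $k_r\in K$, it is continuous in $r$, and
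$$\|J_Kk_r-k_r\|=\|\Delta_K^{1/2}k_r-k_r\|\le e^{r/2}-1.$$
Let $(e_i)$ be an orthonormal basis of $L$. Put $h_i=k_r\otimes w_re_i$ and $s_i=s_i(r)=s(h_i)$. Since $s_i\xi_\f=h_i$ and $\xi_\f s_i=Jh_i$, the first limit in a) follows.

For $b\in M_r$ we have $\ell(h_i)^*b\,\ell(h_j)=\delta_{ij}\f(b)$, and $\ell(h_i)^*$ vanishes on $L^2(M_r)$. This gives the usual moment formula \cite{Sh2}. The value of $E_r$ on a word in $M_r$ and the $s_i$ is a sum over the noncrossing pairings of the letters $s_i$. Each term is obtained by repeatedly replacing an innermost pair $s_ibs_j$ by $\delta_{ij}\f(b)$. In particular $E_r(s_is_j)=\delta_{ij}$. Since the spaces $L^2(M_r)$ increase to a dense subspace, this proves the rest of a).

In the word $(w^*w)^m$, a noncrossing pairing always joins a $w$ to a $w^*$. An innermost pair contributes $\sum f_iu_i^*u_i=1$ or $\sum f_i\f(u_iu_i^*)=1$. So $E_r((w^*w)^m)$ is the number of such pairings. This number is $\int y^{2m}d\mu(y)$, where $\mu$ is the semicircle law on $[-2,2]$. The density of $\mu$ is at most $1/\pi$, whence
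$$E_r\big(\delta(\delta+w^*w)^{-1}\big)=\int\frac{\delta}{\delta+y^2}\,d\mu(y)\le\delta^{1/2}.\qedhere$$
\end{proof}

\begin{theorem}\label{transit}
There is a continuous map $u:\Sigma\times(0,1]\to U(M)$ such that
$$\|u(\psi,\varepsilon)\,\psi\,u(\psi,\varepsilon)^*-\f\|<\varepsilon\qquad\text{for all }\psi,\varepsilon.$$
\end{theorem}
\begin{proof}
Write $x=(\psi,\varepsilon)$ and $\delta=\delta(x)=(\varepsilon/9)^4$. For a unitary $u$, the Powers--St\o rmer inequality gives
$$\|u\xi_\psi-\xi_\f u\|^2\le\|u\psi u^*-\f\|.$$
By \cite{CS}, for each $x$ there is thus a unitary $u$ with $\|u\xi_\psi-\xi_\f u\|<\delta$. By Kaplansky's theorem we may take it in some $M_r$. The inequality persists on a neighbourhood of $x$. Hence there are a countable locally finite partition of unity $(f_i)$ on $\Sigma\times(0,1]$ and unitaries $u_i\in\bigcup_rM_r$ such that
$$\zeta_i(x):=u_i\xi_\psi-\xi_\f u_i\quad\text{satisfies}\quad\|\zeta_i(x)\|<\delta(x)\text{ whenever }f_i(x)>0.$$
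For $0<r<1$ put
$$w=\sum_if_i(x)^{1/2}s_i(r)u_i,\qquad a=w(\delta+w^*w)^{-1/2},\qquad z(x,r)=Z_r(a).$$
The elements $w$ and $a$ are norm continuous in $(x,r)$, so the unitary $z(x,r)$ is strongly continuous.

We estimate the error along a sequence on which $r\to0$ and $x$ converges to a point $x_0$. Put $\delta_0=\delta(x_0)$. Eventually only a fixed finite set of indices $i$ occurs, and the corresponding $u_i$ belong to $M_r$. We have
$$w\xi_\psi-\xi_\f w=\sum_if_i(x)^{1/2}s_i(r)\zeta_i(x)+\sum_if_i(x)^{1/2}\big(s_i(r)\xi_\f-\xi_\f s_i(r)\big)u_i.$$
By \ref{semi} a), the second sum tends to $0$, and the squared norm of the first tends to $\sum f_i(x_0)\|\zeta_i(x_0)\|^2$. Therefore
$$\limsup\|w\xi_\psi-\xi_\f w\|\le\delta_0.$$

If $b$ is selfadjoint and $g$ is a real Lipschitz function, then $\|g(b)\xi-\xi g(b)\|\le\mathrm{Lip}(g)\|b\xi-\xi b\|$. This follows from the joint spectral measure of left and right multiplication by $b$. Apply it in $M_2(M)$ with
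$$b=\begin{pmatrix}0&w\\w^*&0\end{pmatrix},\qquad\xi=\begin{pmatrix}\xi_\f&0\\0&\xi_\psi\end{pmatrix},\qquad g(y)=y(\delta+y^2)^{-1/2}.$$
Here $\mathrm{Lip}(g)=\delta^{-1/2}$, and in each commutator the two nonzero entries have the same norm. We get
\begin{equation}\label{e1}
\limsup\|a\xi_\psi-\xi_\f a\|\le\delta_0^{1/2}.
\end{equation}
Next, $1-a^*a=\delta(\delta+w^*w)^{-1}$, and $\|\psi-\psi\circ E_r\|\to0$ along the sequence. So \ref{semi} b) gives
\begin{equation}\label{e2}
\limsup\|(1-a^*a)^{1/2}\xi_\psi\|\le\delta_0^{1/4}.
\end{equation}

Put $\eta=\xi_\f a$. We have $\|D_r^*\xi_\psi-\xi_\psi\oplus0\|\to0$ and $\|v_r\eta-\eta\|\le\|v_r\xi_\f-\xi_\f\|\to0$. From (\ref{halmos}), (\ref{e1}) and (\ref{e2}), the number $\gamma=\|z\xi_\psi-\eta\|$ satisfies $\limsup\gamma\le2\delta_0^{1/4}$. The vector functional $\omega_\eta$ on $M$ is dominated by $\f$, because right multiplication by $a$ is a contraction in $M'$. Hence
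$$\|\f-\omega_\eta\|=1-\|\eta\|^2\le2\gamma,\qquad\|z\psi z^*-\omega_\eta\|\le2\gamma.$$
It follows that $\limsup\|z\psi z^*-\f\|\le8\delta_0^{1/4}$, while $\varepsilon\to9\delta_0^{1/4}$.

Since the sequence was arbitrary, each $x_0$ has an open neighbourhood $\mathcal O$ and a number $r_{\mathcal O}\in(0,1)$ such that $\|z\psi z^*-\f\|<\varepsilon$ for all $x\in\mathcal O$ and $r\le r_{\mathcal O}$. Take a partition of unity $(g_{\mathcal O})$ subordinate to these neighbourhoods, and put $r(x)=\sum g_{\mathcal O}(x)r_{\mathcal O}$. Then $r(x)\le r_{\mathcal O}$ for some $\mathcal O$ containing $x$. So $u(x)=z(x,r(x))$ has the required property.
\end{proof}

\section{Change of state in the free product}

Identify $M$ with the first free factor of $\MM$, and let $E:\MM\to M$ be the state preserving conditional expectation. For each $\psi\in\Sigma$ we shall find a free complement of $M$ in $\MM$ with respect to $\psi\circ E$. The idea is that the regular representation of $\R$ absorbs the Connes cocycle, as in the uniqueness of the dominant weight \cite{CT}. The operators involved form an $M$-valued semicircular system in the sense of \cite{Sh2}; see also \cite{KW}.

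Cutting each word of the Fock space at the letters from the second copy of $H_\C$, we get
$$L^2(\MM)=\bigoplus_{n\ge0}\mathcal F_n,\qquad\mathcal F_n=L^2(M)\otimes\big(H_\C\otimes L^2(M)\big)^{\otimes n}.$$
The left action of $M$ is on the first leg, and its right action is on the last leg. Also $\ell(0\oplus h)\Xi=\xi_\f\otimes h\otimes\Xi$. We view $H_\C$ as $L^2(\R,L_\C)$. For $n\ge1$, we view a vector of $\mathcal F_n$ as a function of the variable $y\in\R$ of its first $H_\C$ leg.

Fix $\psi\in\Sigma$ and let $c_y=[D\psi:D\f]_y\in U(M)$. The vector $\xi_\psi\in\mathcal F_0$ is the cone vector of $\psi\circ E$. Since $[D(\psi\circ E):D(\f\circ E)]_t=c_t$, we have
\begin{equation}\label{modular}
\Delta_{\psi\circ E}^{it}\,\Xi=c_t\big(\Delta_{\f\circ E}^{it}\,\Xi\big)c_t^*.
\end{equation}
For $h\in H_\C$ define an operator $\ell_\psi(h)$, mapping $\mathcal F_n$ to $\mathcal F_{n+1}$, by
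$$(\ell_\psi(h)\Xi)(y)=\xi_\psi c_y\otimes h(y)\otimes c_y^*\,\Xi.$$
For $h\in H$ put $s_\psi(h)=\ell_\psi(h)+\ell_\psi(h)^*$. Note that $s_\f(h)=s(0\oplus h)$. Since $\langle a\xi_\psi c_y,\xi_\psi c_y\rangle=\psi(a)$ for $a\in M$, we have
\begin{equation}\label{rel}
\ell_\psi(h)^*a\,\ell_\psi(k)=\psi(a)\langle k,h\rangle1,\qquad\ell_\psi(h)^*\mathcal F_0=0.
\end{equation}

The vector $\xi_\psi$ is norm continuous in $\psi$, and each $c_y$ is strongly continuous in $\psi$ \cite[IX.1]{Ta}. By dominated convergence, $\ell_\psi(h)$ and its adjoint are strongly continuous in $\psi$. Hence so is $s_\psi(h)$.

\begin{lemma}\label{covariant}
The isometry $V:H_\C\to L^2(\MM)$, $Vh=\ell_\psi(h)\xi_\psi$, satisfies
$$V\Delta_H^{it}=\Delta_{\psi\circ E}^{it}V,\qquad VJ_H=JV.$$
\end{lemma}
\begin{proof}
We have $(Vh)(y)=\xi_\psi c_y\otimes h(y)\otimes c_y^*\xi_\psi$. The second identity follows from $J(\xi_\psi c_y)=c_y^*\xi_\psi$. For the first, (\ref{modular}) gives $\Delta_\f^{it}\xi_\psi=c_t^*\xi_\psi c_t$. With the cocycle identity $c_t\sigma_t^\f(c_{y-t})=c_y$ we obtain
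$$\Delta_\f^{it}(\xi_\psi c_{y-t})=c_t^*\xi_\psi c_y,\qquad\Delta_\f^{it}(c_{y-t}^*\xi_\psi)=c_y^*\xi_\psi c_t.$$
By (\ref{modular}) again, $(\Delta_{\psi\circ E}^{it}Vh)(y)=\xi_\psi c_y\otimes h(y-t)\otimes c_y^*\xi_\psi$.
\end{proof}

\begin{lemma}\label{generate}
The operators $s_\psi(h)$, $h\in H$, belong to $\MM$. Together with $M$ they generate $\MM$.
\end{lemma}
\begin{proof}
The commutant of $\MM$ is generated by the right action of $M$ and the operators $\rho(k)+\rho(k)^*$, $k\in H$, where
$$\rho(k)\Xi=J\ell(0\oplus k)J\,\Xi=\Xi\otimes J_Hk\otimes\xi_\f.$$
The operator $\ell_\psi(h)$ commutes with the right action of $M$ and with $\rho(k)$. Its adjoint commutes with $\rho(k)$ on $\mathcal F_n$ for $n\ge1$. Let $X,Y:\mathcal F_0\to\mathcal F_1$ be the restrictions of $\ell_\psi(h)$ and $\rho(k)$. Then the commutator $[s_\psi(h),\rho(k)+\rho(k)^*]$ vanishes on $\mathcal F_0^\perp$ and equals $X^*Y-Y^*X$ on $\mathcal F_0$.

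By \ref{covariant}, $Vh$ is fixed by the Tomita operator of $\xi_\psi$. So $\langle Vh,z\xi_\psi\rangle$ is real for every selfadjoint $z\in\MM'$. Take $z=R^*(\rho(k)+\rho(k)^*)R$, where $R$ is right multiplication by $b\in M$. We find that $\langle X(\xi_\psi b),Y(\xi_\psi b)\rangle$ is real. As $\xi_\psi M$ is dense in $\mathcal F_0$, the operator $Y^*X$ is selfadjoint. Thus the commutator vanishes, and $s_\psi(h)\in\MM$.

Let $Q\subset\MM$ be the von Neumann algebra generated by $M$ and the $s_\psi(h)$. Since $\xi_\psi$ is separating, \ref{covariant} gives $\sigma_t^{\psi\circ E}(s_\psi(h))=s_\psi(\Delta_H^{it}h)$. So $Q$ is invariant under $\sigma^{\psi\circ E}$. By Takesaki's theorem on conditional expectations, it suffices to show that $Q\xi_\psi$ is dense.

Its closure contains $\mathcal F_0$. Suppose that it contains $\mathcal F_0,\dots,\mathcal F_n$. Then it contains $a\ell_\psi(h)\Xi$ for $a\in M$, $h\in H+iH$ and $\Xi\in\mathcal F_n$. These vectors are the images of the vectors $a\xi_\psi\otimes h\otimes\Xi$ under a unitary of $\mathcal F_{n+1}$, namely the one which multiplies the first leg on the right by $c_y$ and the third leg on the left by $c_y^*$. Hence they span a dense subspace of $\mathcal F_{n+1}$, and we conclude by induction.
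\end{proof}

\begin{proposition}\label{extension}
Each $\alpha\in\Aut(M)$ extends to an automorphism $\tilde\alpha$ of $\MM$ such that, with $\psi=\f\circ\alpha^{-1}$,
$$\tilde\alpha(s_\f(h))=s_\psi(h)\quad(h\in H),\qquad U_{\tilde\alpha}(x\xi_\f)=\tilde\alpha(x)\xi_\psi\quad(x\in\MM).$$
The map $\alpha\mapsto\tilde\alpha$ is continuous.
\end{proposition}
\begin{proof}
The relations (\ref{rel}) determine the value of $\psi\circ E$ on every word in $M$ and the $s_\psi(h)$. As $\psi\circ\alpha=\f$, they give
\begin{align*}
&\psi\circ E\big(\alpha(a_0)s_\psi(h_1)\alpha(a_1)\cdots s_\psi(h_n)\alpha(a_n)\big)\\
&\qquad=\f\circ E\big(a_0s_\f(h_1)a_1\cdots s_\f(h_n)a_n\big).
\end{align*}
Both states are faithful and normal, and by \ref{generate} both families of words generate $\MM$. So $\tilde\alpha$ exists and $\f\circ E\circ\tilde\alpha^{-1}=\psi\circ E$. This gives the formula for $U_{\tilde\alpha}$. Continuity follows from (\ref{conv}) and the strong continuity of $s_\psi(h)$ in $\psi$.
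\end{proof}

\section{Automorphisms of the factor with Lebesgue spectrum}

We can now prove the main result.

\begin{theorem}\label{main}
Let $M$ be the free Araki--Woods factor with countable Lebesgue spectrum. Then $\Aut(M)$ is contractible in the $u$-topology, and the Polish group $\Out(M)$ is a $K(\Z,3)$.
\end{theorem}
\begin{proof}
By \ref{unitary} there is a continuous map $\kappa:U(M)\times[0,1]\to U(M)$ with $\kappa(u,0)=1$ and $\kappa(u,1)=u$. With $u(\psi,\varepsilon)$ as in \ref{transit}, put for $0\le t<1$
$$\alpha^{(t)}=\Ad\kappa\big(u(\f\circ\alpha^{-1},1-t),\,\min(2t,1)\big)\circ\alpha.$$
This is jointly continuous in $(\alpha,t)$, and $\alpha^{(0)}=\alpha$. Moreover
\begin{equation}\label{almost}
\|\f\circ(\alpha^{(t)})^{-1}-\f\|<1-t\qquad\text{for }t\ge1/2.
\end{equation}
Take $\theta_t$ as in section 3, with $L_0=0$. Define $F(\alpha,0)=\alpha$, $F(\alpha,1)=\id$ and
$$F(\alpha,t)=\theta_t\,\widetilde{\alpha^{(t)}}\,\theta_t^{-1},\qquad0<t<1.$$
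By \ref{extension}, $F$ is continuous for $0<t<1$. To check the ends, let $\alpha_n\to\alpha$ and $t_n\in(0,1)$, and write $\beta_n=\alpha_n^{(t_n)}$.

Suppose that $t_n\to0$. Then $\beta_n\to\alpha$, so $U_{\tilde\beta_n}I_1=I_1U_{\beta_n}\to I_1U_\alpha$ strongly. By \ref{ends}, $F(\alpha_n,t_n)\to\alpha$.

Suppose that $t_n\to1$. Then $\psi_n=\f\circ\beta_n^{-1}\to\f$ by (\ref{almost}). For $h_1,\dots,h_m\in H$,
$$U_{\tilde\beta_n}I_2\big(s(h_1)\cdots s(h_m)\xi_\f\big)=s_{\psi_n}(h_1)\cdots s_{\psi_n}(h_m)\xi_{\psi_n}.$$
The right side tends to $s_\f(h_1)\cdots s_\f(h_m)\xi_\f$. So $U_{\tilde\beta_n}I_2\to I_2$ strongly, and $F(\alpha_n,t_n)\to\id$ by \ref{ends}.

Thus $F$ is a contraction of $\Aut(M)$. The statement on $\Out(M)$ follows from \ref{out}.
\end{proof}

These computations classify bundles. Part a) below is the counterpart of the triviality theorem of Evington and Pennig \cite{EP} for the hyperfinite II$_1$ factor.

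\begin{corollary}
Let $M$ be as in (I), (II) or (III).
\begin{enumerate}
\item[a)] In cases (I) and (III), every principal $\Aut(M)$-bundle over a paracompact space is trivial. Principal $\Out(M)$-bundles over a CW complex $X$ are classified by $H^4(X,\Z)$.
\item[b)] In case (II), principal $\Aut(M)$-bundles over a CW complex $X$ are classified by $H^2(X,\Sd(M))$, where $\Sd(M)$ is discrete.
\end{enumerate}
\end{corollary}
\begin{proof}
A locally trivial bundle with contractible fibre over a paracompact space has a section \cite{Do}. By \ref{free}, \ref{ap} and \ref{main}, the classifying spaces of $\Out(M)$ in a) and of $\Aut(M)$ in b) are a $K(\Z,4)$ and a $K(\Sd(M),2)$ respectively.
\end{proof}

\begin{remark}
Every countable torsion-free abelian group embeds in $\R_+^*$. By \ref{ap} and \ref{main}, each such group is therefore the fundamental group of $\Aut(M)$ for a full factor $M$ of type III. When $\Lambda$ is dense in $\R_+^*$, the factor in \ref{ap} is of type III$_1$. So contractibility in \ref{main} is not a consequence of the type alone.
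\end{remark}

Two questions are not settled here. We have not treated free Araki--Woods factors with singular continuous spectrum, where the argument of section 6 is not available. We also do not know whether the contractible and locally contractible group $\Aut(L(\F_\infty))$ is an absolute retract.

\begin{thebibliography}{99}
\bibitem{AV} E. Andruchow, A. Varela, Homotopy of vector states, arXiv preprint, August 2000.
\bibitem{Co} A. Connes, Almost periodic states and factors of type III$_1$, J. Funct. Anal. 16 (1974), 415--445.
\bibitem{CS} A. Connes, E. St\o rmer, Homogeneity of the state space of factors of type III$_1$, J. Funct. Anal. 28 (1978), 187--196.
\bibitem{CT} A. Connes, M. Takesaki, The flow of weights on factors of type III, T\^ohoku Math. J. 29 (1977), 473--575.
\bibitem{DP} M. Dadarlat, U. Pennig, A Dixmier--Douady theory for strongly self-absorbing C$^*$-algebras, J. Reine Angew. Math. 718 (2016), 153--181.
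\bibitem{DD} J. Dixmier, A. Douady, Champs continus d'espaces hilbertiens et de C$^*$-alg\`ebres, Bull. Soc. Math. France 91 (1963), 227--284.
\bibitem{Do} A. Dold, Partitions of unity in the theory of fibrations, Ann. of Math. 78 (1963), 223--255.
\bibitem{EP} S. Evington, U. Pennig, Locally trivial W$^*$-bundles, arXiv:1601.05964.
\bibitem{Ha} U. Haagerup, The standard form of von Neumann algebras, Math. Scand. 37 (1975), 271--283.
\bibitem{HN} M. Hartglass, B. Nelson, Non-tracial free graph von Neumann algebras, J. Funct. Anal. (2020).
\bibitem{He} A. Henriques, A $K(\Z,4)$ in nature, notes of a lecture at MSRI (joint work with A. Bartels and C. Douglas).
\bibitem{Je} D. Jekel, The unitary group of a II$_1$ factor is SOT-contractible, arXiv:2508.05834.
\bibitem{KW} R. Kumar R, M. Wirth, Operator-valued twisted Araki--Woods algebras, arXiv preprint, 2024.
\bibitem{Mi} E. Michael, Continuous selections II, Ann. of Math. 64 (1956), 562--580.
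\bibitem{NV} S. Novac, S. Vaes, Outer automorphism groups of III$_1$ factors, arXiv:2612.03926.
\bibitem{OA} OpenAI, An isomorphism of the free group factors, preprint, September 2026, github.com/openai/math.
\bibitem{Oz} N. Ozawa, Contractibility of the automorphism group of a von Neumann algebra, arXiv:2412.17564.
\bibitem{PT} S. Popa, M. Takesaki, The topological structure of the unitary and automorphism groups of a factor, Comm. Math. Phys. 155 (1993), 93--101.
\bibitem{Sh1} D. Shlyakhtenko, Free quasi-free states, Pacific J. Math. 177 (1997), 329--368.
\bibitem{Sh2} D. Shlyakhtenko, $A$-valued semicircular systems, J. Funct. Anal. 166 (1999), 1--47.
\bibitem{Sh3} D. Shlyakhtenko, On the isomorphism of semicircular algebras: free complementation in free group factors, arXiv:2610.19590.
\bibitem{ST} S. Stolz, P. Teichner, What is an elliptic object?, London Math. Soc. Lecture Note Ser. 308 (2004), 247--343.
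\bibitem{Ta} M. Takesaki, Theory of Operator Algebras II, Springer, 2003.
\bibitem{Va} S. Vaes, \'Etats quasi-libres libres et facteurs de type III (d'apr\`es D. Shlyakhtenko), Ast\'erisque 299 (2005), 329--350.
\end{thebibliography}

\end{document}
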